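\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\isomto}{\overset{\sim}{\to}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\rk{rk}
\def\bQ{\mathbf{Q}} \def\bZ{\mathbf{Z}} \def\bR{\mathbf{R}} \def\bC{\mathbf{C}}
\def\bi{\mathbf{i}} \def\bj{\mathbf{j}}
\def\cO{\mathcal{O}} \def\cF{\mathcal{F}} \def\cD{\mathcal{D}} \def\cX{\mathcal{X}}
\def\cP{\mathcal{P}} \def\cL{\mathcal{L}} \def\cS{\mathcal{S}} \def\cE{\mathcal{E}}
\def\cM{\mathcal{M}} \def\cB{\mathcal{B}}
\def\rH{\mathrm{H}} \def\rHH{\mathrm{HH}} \def\Td{\mathrm{Td}} \def\Ob{\mathrm{Ob}}
\def\ev{\mathrm{ev}} \def\Fr{\mathrm{Fr}} \def\ctop{c_{\mathrm{top}}}
\def\fg{\mathfrak{g}} \def\ft{\mathfrak{t}} \def\ff{\mathfrak{f}} \def\fs{\mathfrak{s}}
\def\fp{\mathfrak{p}} \def\fk{\mathfrak{k}} \def\fsl{\mathfrak{sl}} \def\fS{\mathfrak{S}}
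\def\sA{\mathsf{A}} \def\sG{\mathsf{G}} \def\sC{\mathsf{C}} \def\sD{\mathsf{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Derived equivalences of holomorphic symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taelman proved that derived equivalences between holomorphic symplectic varieties preserve the Looijenga--Lunts--Verbitsky Lie algebra. We extend this theorem to all projective holomorphic symplectic orbifolds. The Lie algebra is then built from the Chen--Ruan product, and it involves the twisted sectors.

We deduce that derived equivalent symplectic orbifolds have isomorphic rational Chen--Ruan rings, by an isomorphism that respects the Hodge structures and comes from an algebraic cycle. Taking integral structures into account, we also prove that a hyperk\"ahler variety of any deformation type has only finitely many Fourier--Mukai partners.
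\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $X$ be a smooth projective complex variety, with bounded derived category $\cD X$. Each class in $\rH^2(X,\bQ)$ with the hard Lefschetz property gives an $\fsl_2$-triple of operators on $\rH(X,\bQ)$. These triples generate the LLV Lie algebra $\fg(X)$ of Looijenga--Lunts \cite{LL} and Verbitsky \cite{V96}.

\begin{theorem}[{Taelman \cite[Theorem A]{Ta}}]\label{thm:taelman}
If $\Phi\colon \cD X_1\isomto \cD X_2$ is an equivalence between holomorphic symplectic varieties, then its cohomological transform $\Phi^\rH$ conjugates $\fg(X_1)$ onto $\fg(X_2)$.\qed
\end{theorem}

Taelman deduced that derived equivalent hyperk\"ahler varieties have isomorphic rational Hodge structures in each degree, as predicted by Orlov. Leijnse \cite{Le} extended this to many other holomorphic symplectic varieties. Maulik, Shen and Yin \cite{MSY} obtained a multiplicative isomorphism of homological motives for type $\mathrm{K3}^{[n]}$, and Abuaf \cite{Ab} did so for all holomorphic symplectic varieties and their direct factors.

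These results concern varieties, whereas many equivalences in the subject involve orbifolds. The basic example is the McKay equivalence between the Hilbert scheme $S^{[n]}$ of a K3 surface and the stack $[S^n/\fS_n]$ \cite{BKR,Ha}. For $n\geq 2$ the two sides have second Betti numbers $23$ and $22$. So the LLV Lie algebra of ordinary cohomology is not a derived invariant of orbifolds. In this paper we show that the LLV Lie algebra of Chen--Ruan cohomology is.

\subsection{The LLV Lie algebra of an orbifold}
A \emph{symplectic orbifold} is a connected, smooth and proper Deligne--Mumford stack $\cX$ over $\bC$ that has a projective coarse space and admits a nowhere degenerate holomorphic $2$-form. We allow generic stabilizers, and $\cX$ need not be a quotient by a finite group. Equivalences are understood to be of Fourier--Mukai type. This is automatic when the generic stabilizers are trivial \cite{Ka04}.

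We write $\rH(\cX,\bC)$ for the Chen--Ruan cohomology ring \cite{CR}. In \S~\ref{sec:orbifold} we normalize its product, and define a rational form $\rH(\cX,\bQ)$ that contains all Mukai vectors. The LLV construction applied to this ring gives a rational Lie algebra $\fg(\cX)$. For a variety these are the usual objects.

\begin{bigthm}[\S~\ref{subsec:proofA}]\label{thm:A}
Let $\Phi\colon \cD\cX_1\isomto\cD\cX_2$ be an equivalence between symplectic orbifolds. Then the Mukai vector of its kernel defines an isomorphism $\Phi^\rH\colon \rH(\cX_1,\bQ)\isomto\rH(\cX_2,\bQ)$, and conjugation by $\Phi^\rH$ is an isomorphism of rational Lie algebras $\fg(\cX_1)\isomto\fg(\cX_2)$.
\end{bigthm}

As in \cite{Ta}, the strategy is to recover $\fg(\cX)$ from the action of Hochschild cohomology on Hochschild homology. For varieties this action is described by the theorem of Calaque, Rossi and Van den Bergh \cite{CRV}. The direct analogue of that theorem fails for symplectic orbifolds, as Negron and Schedler showed \cite{NS}. Following Ginzburg and Kaledin \cite{GK}, they conjectured that Hochschild cohomology is the Chen--Ruan ring. We need more than an abstract ring isomorphism, namely one that is compatible with the module structure and with Mukai vectors. This is proved in Theorem~\ref{thm:convolution}.

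\subsection{Cohomology rings and Hodge structures}
Let $G(\cX)$ be the connected algebraic group of automorphisms of the vector space $\rH(\cX,\bQ)$ with Lie algebra $\fg(\cX)$.

\begin{bigthm}[\S~\ref{sec:hodge}]\label{thm:B}
Let $\Phi\colon \cD\cX_1\isomto\cD\cX_2$ be an equivalence between symplectic orbifolds. There is an isomorphism of graded $\bQ$-algebras
\[
f\colon \rH(\cX_1,\bQ)\isomto\rH(\cX_2,\bQ)
\]
with the following properties.
\begin{enumerate}
\item In each degree, $f$ is an isomorphism of Hodge structures.
\item Both $f$ and $f^{-1}$ are induced by algebraic cycles, with coefficients in $\overline\bQ$, on the product of the inertia stacks.
\item $\Phi^\rH$ is the composition of $f$, multiplication by a unit of degree $0$, and a rational point of $G(\cX_2)$.
\end{enumerate}
\end{bigthm}

In particular $\cX_1$ and $\cX_2$ have the same orbifold Hodge numbers. This settles the symplectic case of a problem posed by Popa \cite{Po}. For varieties, the isomorphism $f$ is due to Abuaf \cite{Ab}.

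\subsection{Fourier--Mukai partners of hyperk\"ahler varieties}
Theorem~\ref{thm:B} compares derived equivalent varieties rationally. For hyperk\"ahler varieties, the ambiguity that remains is finite.

\begin{bigthm}[\S~\ref{sec:finite}]\label{thm:C}
Let $X$ be a hyperk\"ahler variety. Up to isomorphism, there are only finitely many smooth projective varieties $Y$ with $\cD Y\cong\cD X$.
\end{bigthm}

This is the hyperk\"ahler case of Kawamata's finiteness conjecture \cite{Ka02}. It was proved for K3 surfaces by Bridgeland and Maciocia \cite{BM}, and by Beckmann \cite{Be} when both $X$ and $Y$ are required to be of type $\mathrm{K3}^{[n]}$.

\begin{remark}
The symplectic hypothesis cannot be dropped from Theorem~\ref{thm:A}. For a quintic threefold, $\fg(X)=\fsl_2$ acts irreducibly on the four-dimensional even cohomology. The spherical twist in $\cO_X$ acts there by a transvection, which does not normalize this $\fsl_2$.
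\end{remark}

\begin{remark}
We do not prove that the cycles in Theorem~\ref{thm:B} are inverse to each other modulo rational equivalence. Nor do we prove Theorem~\ref{thm:C} for orbifolds.
\end{remark}

\section{Orbifold cohomology and its LLV Lie algebra}\label{sec:orbifold}

In this section we define the objects that appear in Theorem~\ref{thm:A}. Throughout, $\cX$ is a symplectic orbifold of dimension $2d$, with tangent bundle $T$ and symplectic form $\sigma$.

\subsection{The Chen--Ruan product}\label{subsec:CR}
We refer to \cite{CR,FG,AGV,JKK} for this subsection. Let $I_m$ be the stack of tuples $(x,g_1,\dots,g_m)$ with $x\in\cX$ and $g_i\in\Aut(x)$. It is smooth, and finite over $\cX$. On a component $Z$ of $I_m$ the $g_i$ generate a constant finite group $\Gamma$, and $T_Z=T^\Gamma$. Hence $Z$ is symplectic. We write its dimension as $2d-2c$.

On the inertia stack $I=I_1$ the function $c$ is the age, and we denote it by $a$. Let $\iota$ be the involution $g\mapsto g^{-1}$ of $I$. Put $\rH(\cX,\bC):=\rH^\bullet(I,\bC)$, where a class of type $(p,q)$ on $I$ has bidegree $(p+a,q+a)$. Let $h_p$ and $h_q$ act on such a class by $p+a-d$ and $q+a-d$, and put
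\[
h=h_p+h_q,\qquad h'=h_q-h_p.
\]

View $I_2$ as the stack of triples with $g_1g_2g_3=1$. It has three projections $\ev_i\colon I_2\to I$, and we put $a_i=a\circ\ev_i$. A component $Z$ of $I_2$ determines a $\Gamma$-cover $C\to\mathbf{P}^1$, branched over three points with monodromies $g_i$. The obstruction bundle on $Z$ is
\begin{equation}\label{eq:Ob}
\Ob=(\rH^1(C,\cO_C)\otimes T)^\Gamma\cong\bigoplus_\rho\Hom_\Gamma(\rho,T)^{\oplus r_\rho}.
\end{equation}
Here $\rho$ runs over the irreducible representations of $\Gamma$. By the Chevalley--Weil formula, $r_\rho$ depends only on the eigenvalues of the $\rho(g_i)$, and $\Ob$ has rank
\[
r=a_1+a_2+a_3-2c.
\]

Let $\bi$ be a square root of $-1$. Which one depends only on orientation conventions, and it is fixed in (\ref{eq:riemann}). Put
\[
\langle x_1,x_2,x_3\rangle:=\int_{I_2}\bi^{a_1+a_2+a_3}\,\ev_1^*x_1\cdot\ev_2^*x_2\cdot\ev_3^*x_3\cdot\ctop(\Ob),
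\]
and write $\langle x_1,x_2,x_3\rangle_Z$ for the contribution of $Z$. Define a product $\star$ by
\[
\langle x_1\star x_2,x_3,1\rangle=\langle x_1,x_2,x_3\rangle.
\]
The map $x\mapsto\bi^ax$ identifies $\star$ with the product of Chen and Ruan. This normalization is the sign change of Fantechi and G\"ottsche \cite{FG}. The product is associative, graded commutative and bigraded. For $x$ in the untwisted sector, $x\star-$ is the cup product with the pull-back of $x$ to $I$.

\subsection{Mukai vectors and the rational structure}\label{subsec:mukai}
The pull-back to $I$ of a vector bundle $\cE$ splits into eigenbundles $\cE_\zeta$ for $g$, and one puts $\ch(\cE)=\sum\zeta\ch(\cE_\zeta)$. With $N=T/T^g$, the Todd class is
\[
\Td=\mathrm{td}(T^g)/\ch(\lambda_{-1}N^\vee).
\]
Its constant term is $D^{-1}$, where $D=\det(1-g\,|\,N)>0$. We take the square root with positive constant term and put $v(\cE)=\ch(\cE)\sqrt{\Td}$. The products here are cup products on $I$.

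If $\tau\in\mathrm{Gal}(\overline\bQ/\bQ)$ raises roots of unity to the power $k$, let $[\tau]$ be the automorphism $g\mapsto g^k$ of $I$. Call $x\in\rH^\bullet(I,\overline\bQ)$ \emph{covariant} if $\tau x=[\tau]^*x$ for all $\tau$. The classes $\ch(\cE)$, $\Td$ and $D$ are covariant. We define
\[
\rH(\cX,\bQ):=\sqrt{\Td}\cdot\{\text{covariant classes}\}=D^{-1/2}\cdot\{\text{covariant classes}\}.
\]
This is a graded rational form of $\rH(\cX,\bC)$, with complex conjugation $x\mapsto\iota^*\bar x$. Its graded pieces are Hodge structures. By the normal basis theorem, they are isomorphic to the corresponding pieces of $\rH^\bullet(I,\bQ)(-a)$.

\begin{proposition}\label{prop:rational}
$\rH(\cX,\bQ)$ is closed under $\star$.
\end{proposition}

The proof is in \S~\ref{subsec:rational}. Until then we only use the complex form of the next definition.

\subsection{The LLV Lie algebra}\label{subsec:LLV}
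Let $\sA\subset\End\rH(\cX,\bC)$ be the algebra of the operators $e_x=x\star-$. If $\lambda$ has degree $2$ and $e_\lambda$ has the hard Lefschetz property for $h$, then there is a unique $\fsl_2$-triple $(e_\lambda,h,f_\lambda)$. This holds for ample classes on the coarse space, and hence on a Zariski dense open set. Let $\fg(\cX)$ be generated by these triples for $\lambda\in\rH^2(\cX,\bQ)$. By density, $\fg(\cX)_\bC$ is generated by the triples with $\lambda\in\rH^2(\cX,\bC)$.

Let $e_\sigma$ be the cup product with a non-zero multiple of the class of $\sigma$, to be fixed in \S~\ref{subsec:slices}. Contraction with the inverse form on each component of $I$ completes it to a triple $(e_\sigma,h_p,f_\sigma)$. The conjugate triple $(e_{\bar\sigma},h_q,f_{\bar\sigma})$ commutes with this one, by uniqueness of the third member. As in \cite[\S~2.4]{Ta}, the triples $(e_{\bar\sigma}\pm e_\sigma,h,f_{\bar\sigma}\pm f_\sigma)$ show that $f_\sigma\in\fg(\cX)_\bC$. Hence the Weyl element
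\begin{equation}\label{eq:w}
w:=\exp(-e_\sigma)\exp(f_\sigma)\exp(-e_\sigma)
\end{equation}
is a complex point of $G(\cX)$. It satisfies $wh'w^{-1}=h$.

\section{Functions on the loop stack}\label{sec:loops}

In this section we treat Hochschild homology as the space of class functions on a group with odd coordinates, and prove a Weyl integration formula for that group.

\subsection{The loop group}\label{subsec:loopgroup}
Let $\Delta$ be the diagonal of $\cX$. The derived loop stack $\cL=\cX\times_{\cX\times\cX}\cX$ is a group over $\cX$, with truncation $I$. Its algebra of functions $\cF=\Delta^*\Delta_*\cO$ is a commutative Hopf algebra in $\cD\cX$. We use the following standard facts \cite{BFN,BN,Mk,FPSS}.
\begin{enumerate}
\item[(L1)] $\cL$ acts on every object of $\cD\cX$, compatibly with morphisms, tensor products and pull-backs. On $\cF$ it acts by conjugation.
\item[(L2)] The factor of $\cF$ belonging to the unit component of $I$ is the augmented algebra $\Sym(\Omega[1])$. The resulting action of $T[-1]$ on a vector bundle is the Atiyah class.
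\item[(L3)] The Hochschild homology $\rHH_\bullet$ of $\cD\cX$ is $\rH^{-\bullet}(\cX,\cF)$. The Chern character of a vector bundle is the trace of the action of $\cL$.
\end{enumerate}
We write classes in $\rH^\bullet(\cX,\cF^{\otimes m})$ as functions $\psi(A_1,\dots,A_m)$ of $m$ loops. By (L1) they are invariant under simultaneous conjugation.

Since $\sigma^d$ trivializes $\omega_\cX$, Grothendieck duality gives a trace map $\Delta_*\cO\to\cO[2d]$. Its pull-back $\cF\to\cO[2d]$ is denoted by $\int dA$. It induces an isomorphism $\cF\cong\cF^\vee[2d]$. It is invariant under left and right translation, by (L1) for $\cX\times\cX$. So $\rHH_\bullet$ is an associative algebra under convolution,
\[
(\varphi_1*\varphi_2)(B)=\int\varphi_1(A)\varphi_2(A^{-1}B)\,dA.
\]
An element of $\rHH^\bullet=\Hom^\bullet(\Delta_*\cO,\Delta_*\cO)=\Hom^\bullet(\cF,\cO)$ is a distribution on $\cL$, and it acts on $\rHH_\bullet$ by convolution. By self-duality of $\cF$, each distribution has the form $\varphi(A)\,dA$. Thus the image $\sA'$ of Hochschild cohomology in $\End\rHH_\bullet$ is
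\begin{equation}\label{eq:Aprime}
\sA'=\{\varphi*-\mid\varphi\in\rHH_\bullet\}.
\end{equation}

\subsection{Odd coordinates}\label{subsec:odd}
Fix a component $i\colon Z\to\cX$ of $I_m$, with group $\Gamma$. Let $V$ be a fibre of $i^*T$, and write $V=V^\Gamma\oplus N$ with $N$ the invariant complement. The equivariant symplectic frames of $i^*T$ form a torsor $\Fr\to Z$ under the reductive group $L=\mathrm{Sp}(V)^\Gamma$. Put $R=\rH^\bullet(\Fr,\cO)$.

The bundle on $Z$ associated with a representation $W$ of $L$ has cohomology $(R\otimes W)^L$. Consequently, morphisms in $\cD Z$ between sums of shifts of such bundles are the same as $L$-equivariant maps of free graded $R$-modules. This lets us use ordinary superalgebra over the graded commutative ring $R$.

The elements of $\Gamma$ are open and closed sections of the truncation of $i^*\cL$. By (L2), the corresponding subgroup of $i^*\cL$ gives a supergroup over $R$ whose unit component has an exterior algebra as its ring of functions. As we are in characteristic zero, this supergroup is
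\[
\sG=\exp(\ft)\rtimes\Gamma,\qquad \ft=R\otimes V[-1].
\]
For a graded commutative $R$-algebra $Q$, the points $\ft(Q)=Q^{-1}\otimes V$ form a nilpotent Lie algebra. A point $x$ acts on $V$ by a nilpotent matrix over the commutative ring $Q^0$, which we also call $x$. By (L1) it preserves $\sigma$. The rule
\[
\langle\xi v,\eta v'\rangle=\xi\eta\,\sigma(v,v')\qquad(\xi,\eta\in Q^{-1})
\]
therefore defines an invariant symmetric form on $\ft(Q)$.

For a symplectic subspace $W\subset V$ of dimension $2n$, we normalize the Berezin measure on $W[-1]$ by $\int e^{\langle x,x\rangle/2}dx=1$. The delta function is then $\delta(x)=\langle x,x\rangle^n/2^nn!$, and
\begin{equation}\label{eq:delta}
\delta(x)=(-1)^n\int e^{-\langle y,x\rangle}dy.
\end{equation}
Recall that under a change of odd variables a Berezin measure is multiplied by the \emph{inverse} of the Jacobian determinant. An invariant measure on $\sG$ is unique up to a constant. We scale $dA$ so that it agrees with $dx$ at the unit.

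\subsection{Slices}\label{subsec:slices}
Let $E$ be the odd affine space $W[-1]$ over $R$, for a representation $W$ of $L$. A \emph{slice} is an $L$-equivariant map $\rho\colon E\to\sG^m$ with $\rho(0)=(g_1,\dots,g_m)$, such that
\begin{equation}\label{eq:chart}
N[-1]\times E\to\sG^m,\qquad(\nu,e)\mapsto \exp(\nu)\rho(e)\exp(-\nu)
\end{equation}
has invertible differential at the origin. Then (\ref{eq:chart}) is an isomorphism onto a component of $\sG^m$. Slices exist because $L$ is reductive.

Let $\cS=\Sym(W^\vee[1])\in\cD Z$ be the algebra of functions on $E$. A slice gives an algebra map $i^*\cF^{\otimes m}\to\cS$, and by adjunction an algebra map $\cF^{\otimes m}\to i_*\cS$. Let $\cF_Z$ be the direct factor of $\cF^{\otimes m}$ belonging to $Z$.

\begin{lemma}\label{lem:slice}
The map $\cF_Z\to i_*\cS$ is an isomorphism.
\end{lemma}

\begin{proof}
This can be checked on cohomology sheaves, in a formal chart on which the stabilizer acts linearly. There $\cF_Z$ is a sum, over tuples $(g_j)$, of the Koszul complexes of the linear maps $(1-g_j)_j\colon V\to V^m$. The cohomology of such a complex is the exterior algebra, over the functions on $V^\Gamma$, on the dual of the cokernel. At the origin its generators give the linear functions on $\sG^m$ that vanish in the directions of conjugation. These restrict to a basis of the linear functions on $E$. Now apply Nakayama's lemma.
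\end{proof}

For $m=1$ we use the slice $x\mapsto ge^x$, with $x\in\ft^g$. This recovers the Hochschild--Kostant--Rosenberg isomorphism $\rHH_\bullet\cong\rH^{-\bullet}(I,\Sym(\Omega_I[1]))$ of \cite{ACH,FPSS}.

On every $Z$ we identify $\rH^\bullet(Z,\Sym(\Omega_Z[1]))$ with $\rH^\bullet(Z,\bC)$ by the Hodge decomposition. In doing so we rescale $p$-forms by the $p$-th power of a universal constant, chosen so that $\tr(e^x|\cE)$ becomes the topological Chern character. Cohomology classes on $Z$ are thus functions on $\ft^\Gamma$. In this notation
\begin{equation}\label{eq:todd}
\ch(\cE)=\tr(ge^x|\cE),\qquad
\Td^{-1}=\det(1-ge^x\,|\,N)\cdot\det\Big(\frac{e^x-1}{x}\,\Big|\,V^g\Big)
\end{equation}
on $I$. From now on we identify $\rHH_\bullet$ with $\rH(\cX,\bC)$ by
\[
\varphi\mapsto\widetilde\varphi,\qquad\widetilde\varphi(x)=\varphi(ge^x)\sqrt{\Td}(x).
\]
The Hochschild grading then corresponds to $-h'$.

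The function $\langle x,x\rangle/2$ is a universal multiple of the class of $\sigma$, and we use this multiple to define $e_\sigma$. Then the element (\ref{eq:w}) is the Fourier transform on $\ft^g$:
\begin{equation}\label{eq:fourier}
(w\widetilde\varphi)(y)=\int e^{-\langle y,x\rangle}\widetilde\varphi(x)\,dx.
\end{equation}
Indeed, both sides are multiplicative for orthogonal sums. On a plane with odd coordinates $\xi,\eta$, both send $1,\xi,\eta,\xi\eta$ to $-\xi\eta,\xi,\eta,1$.

\begin{proposition}\label{prop:transform}
Let $\Phi\colon\cD\cX_1\isomto\cD\cX_2$ have kernel $\cP$, and let $\Phi^\rH$ be the correspondence $v(\cP)$ between the inertia stacks. Then $\Phi^\rH$ is an isomorphism defined over $\bQ$. It commutes with $h'$ and conjugates $\sA'_1$ onto $\sA'_2$. It also preserves the sesquilinear form
\[
(x,y)=\int_I(-1)^p\,x\cdot\bar y,
\]
where $p$ denotes the holomorphic degree of $x$ on $I$.
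\end{proposition}

\begin{proof}
Let $\Phi_*$ be the map induced on Hochschild homology. It is a graded isomorphism, compatible with the action of Hochschild cohomology. From $\cP=(\mathrm{id}\boxtimes\Phi)(\Delta_*\cO)$ we get $v(\cP)=(\mathrm{id}\otimes\Phi_*)v(\Delta_*\cO)$. By Riemann--Roch for stacks \cite{To}, $v(\Delta_*\cO)$ is the class of the diagonal of $I$. Hence $\Phi^\rH=\Phi_*$.

Products, pull-backs and push-forwards of covariant classes are covariant, so $\Phi^\rH$ is rational. Put $x^\vee=(-1)^p\iota^*x$. The inverse of $\Phi$ has kernel $\cP^\vee[2d]$, whose Mukai vector is $v(\cP)^\vee$. So $\Phi^\rH$ preserves $\int_Ix^\vee y$. Since it also commutes with $y\mapsto\iota^*\bar y$, it preserves $(x,y)$.
\end{proof}

\subsection{An integration formula}
Define $\tr_Z\colon\rH^\bullet(Z,\cO)\to\bC$ by the rule $\int_Zx=\tr_Z\int x(y)\,dy$, and likewise for $\cX$. For a function of $m$ loops put
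\[
\oint\psi:=\tr_\cX\int\psi\,dA_1\cdots dA_m.
\]
Take $m=2$ and a slice $\rho$. Let $de$ be a constant $L$-invariant measure on $E$. In the chart (\ref{eq:chart}) write $dA_1dA_2=J(\nu,e)\,d\nu\,de$, and put $J(e)=J(0,e)$.

\begin{lemma}\label{lem:weyl}
There is a constant $\theta\neq0$, depending only on $d$ and $c$, such that
\[
\oint\psi=\theta\cdot\tr_Z\int_EJ(e)\,\psi(\rho(e))\,de\qquad\text{for all }\psi\in\rH^\bullet(\cX,\cF_Z).
\]
\end{lemma}

\begin{proof}
The symplectic volume forms give a Grothendieck trace $t\colon i_*\cO_Z\to\cO[2c]$. The composition $\tr_\cX\circ\,t$ is a multiple of $\tr_Z$, by a non-zero constant that depends only on $d$ and $c$. By Lemma~\ref{lem:slice} and duality for $i$, there is a unique $J'\in\rH^0(Z,\cS)$ such that
\[
\int\psi\,dA_1dA_2=t\int_EJ'\psi\,de
\]
as morphisms $\cF_Z\to\cO[4d]$. We must compare $J'$ with $J$.

The constant term of $J'$ is a locally constant function, so it can be computed in the linear chart of Lemma~\ref{lem:slice}. There the Koszul complex on $V^2$ is the tensor product of the Koszul complex on $N$ and the exterior algebra on $W^\vee$. Both integrals are projections onto the top exterior power. Their ratio is the inverse determinant of $N\oplus W\to V^2$. Thus $J'(0)$ equals $J(0)$ up to a non-zero factor depending only on the dimensions. In particular $J'$ is invertible.

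Let $\varepsilon$ be the Euler derivation of $\cS$, and $\xi$ the corresponding derivation of $\cF_Z$. Integration by parts gives
\begin{equation}\label{eq:parts}
\int\xi(\psi)\,dA_1dA_2=\int q\,\psi\,dA_1dA_2,\qquad q=\rk W-\varepsilon(J')/J'.
\end{equation}
This is an equality of morphisms in $\cD\cX$. After pull-back to $\Fr$ it therefore holds for all functions $\psi$ on our component of $\sG^2$, invariant or not. By (L1), $\xi$ and $q$ are invariant under conjugation. So in the chart (\ref{eq:chart}) the vector field $\xi$ is the Euler field of the factor $E$, and $q$ does not depend on $\nu$.

Integrating by parts in this chart and comparing with (\ref{eq:parts}), we find $\varepsilon(J')/J'=\varepsilon(J)/J$. Hence $J'/J$ is constant.
\end{proof}

\section{The pair of pants}\label{sec:pants}

In this section we compute convolution and prove Theorem~\ref{thm:A}. The method is modelled on the comparison of Haar and Liouville measures on moduli spaces of flat connections \cite{Wi,AMW}, which is related to the Duflo isomorphism in \cite{AM}. We need an equivariant version with odd variables, and we prove it directly.

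\subsection{A presentation}
Fix a component $Z$ of $I_2$. The group
\[
F=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1\gamma_2\gamma_3\rangle
\]
maps onto $\Gamma$ by $\gamma_i\mapsto g_i$. The kernel $\pi$ is the fundamental group of the curve $C$, punctured over the three branch points. It has standard generators $\alpha_j$, $\beta_j$, $\ell_P$, with one $\ell_P$ for each puncture and the relation $\prod[\alpha_j,\beta_j]\prod\ell_P=1$.

Let $\ff$ be the rational Malcev Lie algebra of $\pi$. It is a free pro-nilpotent Lie algebra. Pushing out $F$ along $\pi\to\exp\ff$ gives an extension of the finite group $\Gamma$ by a pro-unipotent group. Such an extension splits, and any two splittings are conjugate. The same holds over each subgroup of $\Gamma$. We fix a splitting, so that $F$ maps to $\exp(\ff)\rtimes\Gamma$.

For a $\Gamma$-module $M$, put $K(M)=\Hom_\Gamma(\rH_1(C),M)$, and write $x^\Gamma$ for the average of $x\in M$. If $M$ is a Lie algebra and $\kappa\in K(M)$, put
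\[
\mu(\kappa)=\frac1{|\Gamma|}\sum_j[\kappa(\alpha_j),\kappa(\beta_j)]\in M^\Gamma.
\]

\begin{lemma}\label{lem:presentation}
There are $u_i\in\exp\ff$, $x_i\in\ff^{g_i}$ and $\kappa\in K(\ff)$ such that $\gamma_i=u_ig_ie^{x_i}u_i^{-1}$ and
\begin{equation}\label{eq:moment}
(x_1+x_2+x_3)^\Gamma+\mu(\kappa)=0.
\end{equation}
For every nilpotent Lie algebra $M$ with $\Gamma$-action, the equivariant homomorphisms $\ff\to M$ correspond bijectively to the solutions of (\ref{eq:moment}) in $\bigoplus M^{g_i}\oplus K(M)$.
\end{lemma}

\begin{proof}
We adapt the construction of symplectic expansions in \cite{Ms}. The Jordan decomposition of $\gamma_i$ gives a first choice of $u_i$ and $x_i$. For $\kappa$ take an equivariant section of $\ff\to\rH_1(C,\bQ)$. The image of $\kappa$ and the $\Gamma$-translates of the $x_i$ generate $\ff$. Give them weights $1$ and $2$ respectively, and let $\ff_k$ be the ideal of weight at least $k$.

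Let $m_i$ be the order of $g_i$. Modulo $\ff_3$, the $\log\ell_P$ are the elements $m_i\,g(x_i)$ with $g\in\Gamma/\langle g_i\rangle$. So the relation in $\pi$ shows that (\ref{eq:moment}) holds modulo $\ff_3$.

Suppose that the left side of (\ref{eq:moment}) lies in $\ff_k$, with $k\geq3$. Modulo $\ff_{k+1}$ it is a sum of brackets with generators. Average this expression over $\Gamma$, and use that the intersection form of $C$ is non-degenerate. The expression then takes the form
\[
\sum_i[z_i,x_i]^\Gamma+d\mu_\kappa(\eta),\qquad z_i\in\ff_{k-2}^{g_i},\quad\eta\in K(\ff_{k-1}).
\]
Replace $u_i$, $x_i$, $\kappa$ by $u_ie^{z_i}$, $e^{-\mathrm{ad}\,z_i}x_i$, $\kappa-\eta$. The error now lies in $\ff_{k+1}$, and the process converges.

Finally, use (\ref{eq:moment}) to eliminate $x_3^\Gamma$. The remaining generators span a space that maps isomorphically to $\rH_1(\pi,\bQ)$, so they generate $\ff$ freely.
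\end{proof}

Let $E$ be the space of solutions of (\ref{eq:moment}) in $\ft$. Eliminating $x_3^\Gamma$ makes it an odd affine space. By the lemma, a point of $E$ gives elements $A_i\in\sG$ with $A_1A_2A_3=1$, where $A_i$ is conjugate to $g_ie^{x_i}$.

The map $\rho=(A_1,A_2)$ is given by universal Lie series, so it is $L$-equivariant. It is a slice. Indeed, its differential at the origin induces the isomorphism $\Hom_\Gamma(\rH_1(\pi),V)\cong\rH^1(F,V)$.

\subsection{The Jacobian}
The space $K(V)$ carries the symmetric form
\[
b(\eta,\eta')=\frac1{|\Gamma|}\sum_j\big(\sigma(\eta\alpha_j,\eta'\beta_j)-\sigma(\eta\beta_j,\eta'\alpha_j)\big).
\]
Choose a quaternionic structure $\bj$ on $V$ that commutes with $\Gamma$ and makes $\sigma(v,\bj v')$ a positive definite Hermitian form. It acts on $K(V)$, and the Hodge decomposition of $\rH^1(C)$ splits $K(V)$ into the two isotropic subspaces $\Ob$ and $\bj\Ob$. By the Riemann bilinear relations, $\Ob$ has a basis $v_1,\dots,v_r$ with
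\begin{equation}\label{eq:riemann}
b(v_k,\bj v_l)=-\bi\,\delta_{kl},
\end{equation}
where $\bi$ is a universal square root of $-1$. This is the $\bi$ of \S~\ref{subsec:CR}.

Write points of $K(\ft)$ as $\kappa=\sum\xi_kv_k+\eta_k\bj v_k$, and normalize $d\kappa$ by $\int\xi_1\eta_1\cdots\xi_r\eta_r\,d\kappa=1$. For $y\in\mathfrak{sp}(V)^\Gamma$ the odd Gaussian integral is
\begin{equation}\label{eq:gauss}
\int e^{-b(y\kappa,\kappa)/2}\,d\kappa=\bi^r\det(y\,|\,\Ob).
\end{equation}
For $y\in\ft^\Gamma$ we have $b(y\kappa,\kappa)/2=\langle y,\mu(\kappa)\rangle$. We give $E$ the measure
\[
de=\delta\big((x_1+x_2+x_3)^\Gamma+\mu(\kappa)\big)\,dx_1\,dx_2\,dx_3\,d\kappa.
\]
It is constant in the coordinates that remain after eliminating $x_3^\Gamma$.

\begin{proposition}\label{prop:jacobian}
We have $J=\sqrt{\Td}(x_1)\sqrt{\Td}(x_2)\sqrt{\Td}(x_3)$, where the $i$-th factor is taken in the sector of $g_i$.
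\end{proposition}

\begin{proof}
We express $J$ as a Reidemeister torsion and apply Poincar\'e duality.

\emph{Step 1: the complexes.} Let $\cB$ be the smash product of $\Gamma$ with the completed enveloping algebra of $\ff$. Let $M$ be a $\cB$-module on which $\ff$ acts nilpotently. Consider the following complexes in degrees $0,1,2$:
\begin{align*}
\sC&\colon\ M\xrightarrow{(\gamma_i-1)_i}M^3\xrightarrow{(1,\,\gamma_1,\,\gamma_1\gamma_2)}M,\\
\sD&\colon\ M^\Gamma\xrightarrow{((x_i)_i,\,\kappa)}\textstyle\bigoplus M^{g_i}\oplus K(M)\xrightarrow{(v_i,\eta)\mapsto(\sum v_i)^\Gamma+\kappa\cdot\eta}M^\Gamma.
\end{align*}
Here $\kappa\cdot\eta=|\Gamma|^{-1}\sum_j(\kappa(\alpha_j)\eta(\beta_j)-\kappa(\beta_j)\eta(\alpha_j))$. The last maps are split surjective, so we may replace $\sC$ and $\sD$ by their truncations in degrees $0,1$. In degree $1$ these truncations consist of the cocycles $F\to M$ and of the equivariant derivations $\ff\to M$. Such a derivation integrates to a cocycle on $\exp(\ff)\rtimes\Gamma$ that vanishes on $\Gamma$. Restriction to $F$ gives a map $\phi\colon\sD\to\sC$.

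For the boundary circles put
\[
\sC_i=[M\xrightarrow{\gamma_i-1}M],\qquad\sD_i=[M^{g_i}\xrightarrow{x_i}M^{g_i}].
\]
Define $\phi_i\colon\sD_i\to\sC_i$ by $u_i$ in degree $0$ and by $u_i(e^{x_i}-1)/x_i$ in degree $1$. The restrictions $\sC\to\sC_i$ and $\sD\to\sD_i$ commute with $\phi$ and $\phi_i$ up to a homotopy, given by evaluating a cocycle at $u_i$. We obtain a map $\phi_0\colon\sD_0\to\sC_0$ between the fibres of $\sD\to\bigoplus_{i=1}^3\sD_i$ and $\sC\to\bigoplus_{i=1}^3\sC_i$.

Every term above has the form $\Hom_\cB(P,M)$ with $P$ finitely generated and projective, and all maps are natural in $M$. The maps $\phi$ and $\phi_i$ are quasi-isomorphisms when $\ff$ acts trivially. By Nakayama's lemma they are natural homotopy equivalences, and so is $\phi_0$.

\emph{Step 2: duality.} After cancelling identity maps, the fibres become
\begin{align*}
\sC_0&\colon\ M\xrightarrow{(1,1,1)}M^3\xrightarrow{(\gamma_1-1,\ \gamma_1\gamma_2-\gamma_1,\ 1-\gamma_3^{-1})}M,\\
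\sD_0&\colon\ M^\Gamma\xrightarrow{(1,1,1,\kappa)}\textstyle\bigoplus M^{g_i}\oplus K(M)\xrightarrow{(v_i,\eta)\mapsto(\sum x_iv_i)^\Gamma+\kappa\cdot\eta}M^\Gamma.
\end{align*}
Put $\sC^*(M)=\sC(M^\vee)^\vee[-2]$, and likewise for $\sD$. Pair $K(M)$ with $K(M^\vee)$ by the formula for $b$. Then $\sD^*$ is $\sD_0$, up to the sign of the last differential.

In both $\sC_0$ and $\sC^*$, cancel the term in degree $0$ against the middle copy of $M$. This leaves the complexes $M^2\to M$ with differentials $(\gamma_1-1,\,1-\gamma_3^{-1})$ and $(\gamma_1^{-1}-1,\,\gamma_3^{-1}-1)$. They differ by the automorphism $(-\gamma_1,-1)$ of $M^2$. We obtain a natural self-equivalence
\begin{equation}\label{eq:self}
\sD^*\simeq\sD_0\xrightarrow{\phi_0}\sC_0\simeq\sC^*\xrightarrow{\phi^*}\sD^*.
\end{equation}

Since $\ff$ is free, $\sD$ is represented by a projective resolution of the trivial $\cB$-module. Hence (\ref{eq:self}) is naturally homotopic to a scalar. To find the scalar, take the trivial module $M=\bQ$. Both $\rH^2(\sD_0)$ and $\rH^2(\sC_0)$ are the quotient of $\bQ^3$ by the vectors of sum zero, and $\phi_0$ induces the identity on it. Moreover $\phi$ is the identity on $\rH^0$. So the scalar is $\pm1$.

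\emph{Step 3: determinants.} Let $Q$ be the ring of functions on $E$, and take $M=Q^0\otimes V$ with the action given by the universal point of $E$. All terms of the complexes have volume forms, namely the symplectic ones and the one chosen on $K(V)$. For a homotopy equivalence $\chi$, let $\tau(\chi)\in(Q^0)^\times/\{\pm1\}$ be the scalar by which it acts on the determinant lines, with odd degrees counted positively.

Under right translation, a tangent vector to $\sG^2$ is a cocycle on $F$, and the differential of $\rho$ is $\phi$ in degree $1$. So $\tau(\phi)$ is the Jacobian determinant of (\ref{eq:chart}) along $\nu=0$, that is, $\tau(\phi)=J^{-1}$. The $u_i$ act with determinant $1$, so (\ref{eq:todd}) gives $\tau(\phi_i)=\Td(x_i)^{-1}$.

We have $\tau(\phi_0)=\tau(\phi)/\prod_{i=1}^3\tau(\phi_i)$. Since $\sigma$ identifies $M$ with $M^\vee$, we also have $\tau(\phi^*)=\tau(\phi)$. The two remaining equivalences in (\ref{eq:self}) have $\tau=\pm1$, because $\gamma_1$ is symplectic and $b$ has Gram determinant $1$ in our basis. Therefore
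\[
J^2=\pm\,\Td(x_1)\Td(x_2)\Td(x_3).
\]

It remains to fix the sign. At the origin of $E$ the differential of (\ref{eq:chart}) commutes with $\bj$, since Lemma~\ref{lem:presentation} holds over $\bQ$. Each volume element used has the form $v_1\wedge\bj v_1\wedge v_2\wedge\bj v_2\wedge\cdots$. In such bases an invertible quaternionic map has positive determinant. So $J(0)>0$, and the proposition follows.
\end{proof}

The constant term $J(0)=(D_1D_2D_3)^{-1/2}$, where $D_i=D\circ\ev_i$, accounts for the square roots of $\det(1-g)$ found by Negron, Schedler and Etingof \cite{NS}.

\subsection{Convolution and the Chen--Ruan product}

\begin{theorem}\label{thm:convolution}
The map $\varphi\mapsto w\widetilde\varphi$ takes $*$ to $\star$. In particular $w\sA'w^{-1}=\sA$.
\end{theorem}

\begin{proof}
Put $t(\varphi_1,\varphi_2,\varphi_3)=\oint\varphi_1(A_1)\varphi_2(A_2)\varphi_3(A_3)$, where $A_3=(A_1A_2)^{-1}$. On the slice $E$ we have $\varphi_i(A_i)=\varphi_i(g_ie^{x_i})$. By Lemma~\ref{lem:weyl} and Proposition~\ref{prop:jacobian}, the contribution of $Z$ to $t$ is
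\[
\theta\cdot\tr_Z\int_E\widetilde\varphi_1(x_1)\widetilde\varphi_2(x_2)\widetilde\varphi_3(x_3)\,de.
\]
Using (\ref{eq:delta}), write the delta function in $de$ as an integral over $y\in\ft^\Gamma$. The integrals over the $x_i$ are then given by (\ref{eq:fourier}), and the integral over $\kappa$ by (\ref{eq:gauss}). The contribution becomes
\[
(-1)^{d-c}\,\theta\cdot\tr_Z\int(w\widetilde\varphi_1)(y)\,(w\widetilde\varphi_2)(y)\,(w\widetilde\varphi_3)(y)\;\bi^r\det(y\,|\,\Ob)\,dy.
\]
Restriction from $\ft^{g_i}$ to $\ft^\Gamma$ is the pull-back $\ev_i^*$. By (L2) we have $\det(y\,|\,\Ob)=\ctop(\Ob)$, and $\bi^r=(-1)^c\,\bi^{a_1+a_2+a_3}$. So the contribution of $Z$ equals
\[
\theta_{d,c}\,\langle w\widetilde\varphi_1,w\widetilde\varphi_2,w\widetilde\varphi_3\rangle_Z
\]
for universal non-zero constants $\theta_{d,c}$.

We claim that $\theta_{d,c}$ does not depend on $c$. Both trilinear forms are multiplicative for products of orbifolds, component by component. Taking powers of the quotient stack of an abelian surface by $\pm1$, we find $\theta_{d,c}=\theta_{1,0}^{\,d}\,z^c$ for a universal $z\neq0$.

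The unit for convolution is the delta function $\delta$ at the identity of $\cL$, and $w\widetilde\delta=1$. Moreover $t(\varphi_1*\varphi_2,\varphi_3,\delta)=t(\varphi_1,\varphi_2,\varphi_3)$. Hence $*$ corresponds to the product $\star_z$ obtained from $\star$ by multiplying the contribution of $Z$ by $z^{c-a_3}$. In particular $\star_z$ is associative on every symplectic orbifold.

Take $\cX=[S^3/\fS_3]$ for a K3 surface $S$. Let $x$ and $y$ be the fundamental classes of the sectors of transpositions and of $3$-cycles. We compare the top degree classes $(x\star_zx)\star_z(y\star_zy)$ and $(x\star_zy)\star_z(x\star_zy)$. Each is a sum over quadruples $(g_1,\dots,g_4)$ of the given cycle types with product $1$. For $z=1$ every quadruple contributes the same non-zero multiple of $\int_Sc_2(S)$, because its fixed locus is $S$ and its obstruction bundle is $T_S$; see \cite{FG}. For general $z$ the contribution is multiplied by $z^n$, with
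\[
n=c(g_1,g_2)-a(g_1g_2)+c(g_3,g_4).
\]
In the first product, six quadruples have $g_1=g_2$ and $n=3$, and six have $g_1\neq g_2$ and $n=2$. In the second, all twelve have $n=3$. Thus $6z^3+6z^2=12z^3$, so $z=1$. The last assertion follows from (\ref{eq:Aprime}).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rational}}\label{subsec:rational}
We must show that $\langle-,-,-\rangle$ takes rational values on $\rH(\cX,\bQ)$. Put
\[
\omega=\bi^{a_1+a_2+a_3}(D_1D_2D_3)^{-1/2}\ctop(\Ob)\in\rH^\bullet(I_2,\overline\bQ).
\]
Let $\tau$ raise roots of unity to the power $k$. Its action on the \'etale fundamental group of $\mathbf{P}^1\setminus\{0,1,\infty\}$ gives an automorphism of the profinite completion of $F$ that sends each $\gamma_i$ to a conjugate of $\gamma_i^k$. This defines an automorphism $\phi$ of $I_2$ over $\cX$, with $\ev_i\circ\phi\cong[\tau]\circ\ev_i$. By the definition of covariance, it suffices to prove that $\tau\omega=\phi^*\omega$.

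Fix $Z$, and write $V=\bigoplus\rho\otimes V_\rho$ over $\overline\bQ$. The group $L$ is a product of classical groups acting on the $V_\rho$, and we give these their standard $\bQ$-forms. By (\ref{eq:Ob}), (\ref{eq:gauss}) and Proposition~\ref{prop:jacobian} we have
\[
\bi^r(D_1D_2D_3)^{-1/2}\prod_\rho\det(y\,|\,V_\rho)^{r_\rho}=\int e^{-b(y\kappa,\kappa)/2}\,J(0)\,d\kappa
\]
as polynomials in $y\in\mathrm{Lie}\,L$. This is an identity of linear algebra, valid for every symplectic representation of $\Gamma$.

The measure $J(0)\,d\kappa$ does not depend on the choice of $d\kappa$. It is obtained from $(V,\sigma,g_i)$ by linear algebra over $\bQ$, and so is $b$. Hence applying $\tau$ to the coefficients of the left side gives the same expression for $V^\tau=\bigoplus\rho^\tau\otimes V_\rho$.

Now $\rho^\tau(g_i)$ and $\rho(g_i^k)$ have the same eigenvalues. So $V^\tau$ has the same numbers $D_i$ and $r_\rho$ as the component $\phi(Z)$. Substituting the Atiyah class for $y$ and multiplying by $(-1)^c$, we obtain $\tau\omega=\phi^*\omega$.\qed

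\subsection{Proof of Theorem~\ref{thm:A}}\label{subsec:proofA}
Let $\fg'(\cX)$ be the complex Lie algebra generated by the $\fsl_2$-triples $(e,h',f)$ with $e\in\sA'$. By Theorem~\ref{thm:convolution} and the identity $wh'w^{-1}=h$, we have $w\fg'(\cX)w^{-1}=\fg(\cX)_\bC$. Since $w$ lies in $G(\cX)$, this gives $\fg'(\cX)=\fg(\cX)_\bC$. By Proposition~\ref{prop:transform}, the map $\Phi^\rH$ conjugates $\fg'(\cX_1)$ onto $\fg'(\cX_2)$ and is defined over $\bQ$.\qed

\section{The four-holed sphere}

In this section we show that $\fg(\cX)$ lives in degrees $-2$, $0$ and $2$. For varieties this comes from hyperk\"ahler metrics. Those do not account for the twisted classes of degree $2$, so we use the lantern relation instead.

\subsection{Dehn twists}
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, and let $\cM$ be its mapping class group relative to the boundary. Write $t_\gamma$ for the Dehn twist along a simple closed curve $\gamma$.

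We use two theorems of Kawazumi and Kuno \cite[\S\S~5--6]{KK}. Choose a base point on each boundary component. The completed Goldman Lie algebra is the span of the free loops modulo the constant loop, completed with respect to the augmentation ideal. It acts on the completed groupoid algebra of $\Sigma$. First, this action identifies it with the Lie algebra of continuous derivations that annihilate the boundary loops. Second, $t_\gamma$ acts as the exponential of $\frac12(\log\gamma)^2$.

\begin{lemma}\label{lem:dehn}
Let $\chi\colon\pi_1(\Sigma)\to\bC$ be an $\cM$-invariant class function with $\chi(\gamma^k)=k^2\chi(\gamma)$ for all $k\in\bZ$. Assume that for some characteristic subgroup $\pi$ of finite index, the linear extension of $\chi$ to $\bC[\pi]$ vanishes on a power of the augmentation ideal. Then there is a homomorphism $\cM\to\bC$ that maps every $t_\gamma$ to $\chi(\gamma)$.
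\end{lemma}

\begin{proof}
Let $\widetilde\Sigma\to\Sigma$ be the cover defined by $\pi$, and let $n$ be its degree. A normal subgroup $\cM_0\subset\cM$ of finite index lifts to the mapping class group of $\widetilde\Sigma$. By assumption, $\chi$ is a continuous $\cM_0$-invariant functional on the completed Goldman Lie algebra of $\widetilde\Sigma$. Differentiating $\chi(\gamma^k)=k^2\chi(\gamma)$ twice in $k$ gives $\chi(\frac12(\log\gamma)^2)=\chi(\gamma)$ for $\gamma\in\pi$.

Consider the Zariski closure of $\cM_0$ in the pro-algebraic group of filtered automorphisms of the completed groupoid algebra of $\widetilde\Sigma$. By the first theorem, $\chi$ restricts to an invariant functional on its Lie algebra. This functional is continuous, because a continuous bijection between linearly compact spaces has a continuous inverse. So it comes from the Lie algebra of an algebraic quotient $P$. After shrinking $\cM_0$ we may assume that $P$ is connected.

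The functional vanishes on commutators, and $P^{\mathrm{ab}}$ is the product of a torus and a vector group. Projecting to the vector group gives a homomorphism $\psi\colon\cM_0\to\bC$ that equals $\chi\circ\log$ on unipotent elements.

Let $\gamma$ be a simple closed curve on $\Sigma$, of order $m$ modulo $\pi$. For sufficiently divisible $k$, the lift of $t_\gamma^k$ is the product of the $(k/m)$-th powers of the twists along $n/m$ disjoint curves. Each of these curves is conjugate to $\gamma^m$. By the second theorem,
\[
\psi(t_\gamma^k)=\frac km\cdot\frac nm\cdot m^2\chi(\gamma)=kn\,\chi(\gamma).
\]
Since $\chi$ is $\cM$-invariant, the transfer of $\psi$ to $\cM$ maps $t_\gamma$ to $n[\cM:\cM_0]\,\chi(\gamma)$. Divide by $n[\cM:\cM_0]$.
\end{proof}

\subsection{The grading of the LLV Lie algebra}

\begin{proposition}\label{prop:order}
$f_\sigma$ is a differential operator of order at most $2$ on the graded commutative algebra $(\rH(\cX,\bC),\star)$.
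\end{proposition}

\begin{proof}
Let $s\in\rHH_\bullet$ be the function with $s(ge^x)=\langle x,x\rangle/2$. Multiplication by $s$ is $e_\sigma$, and $we_\sigma w^{-1}=-f_\sigma$. By Theorem~\ref{thm:convolution} it suffices to prove
\begin{multline}\label{eq:seven}
s(\varphi_1*\varphi_2*\varphi_3)+(s\varphi_1)*\varphi_2*\varphi_3+\varphi_1*(s\varphi_2)*\varphi_3+\varphi_1*\varphi_2*(s\varphi_3)\\
=s(\varphi_1*\varphi_2)*\varphi_3+\varphi_1*s(\varphi_2*\varphi_3)\pm s(\varphi_1*\varphi_3)*\varphi_2,
\end{multline}
where $\pm$ is the Koszul sign.

Let $\Sigma$ be the four-holed sphere, with boundary loops satisfying $\gamma_1\gamma_2\gamma_3\gamma_4=1$. An element $\gamma\in\pi_1(\Sigma)$ gives a word $A_\gamma$ in three loops $A_1,A_2,A_3$. Fix a fourth function $\varphi_4$ and put
\[
\chi(\gamma)=\oint s(A_\gamma)\,\varphi_1(A_1)\varphi_2(A_2)\varphi_3(A_3)\varphi_4(A_{\gamma_4}).
\]
We check the hypotheses of Lemma~\ref{lem:dehn}. Clearly $\chi$ is a class function, and $s(A^k)=k^2s(A)$. The group $\cM$ acts on $\pi_1(\Sigma)$ through pure braids. These preserve the conjugacy classes of the $\gamma_i$, and the braid move $(A,B)\mapsto(ABA^{-1},A)$ preserves $dA\,dB$. So $\chi$ is $\cM$-invariant.

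Choose $\pi$ to be killed by every homomorphism from $\pi_1(\Sigma)$ to a stabilizer group of $\cX$. On a slice for a component of $I_3$, the map $\gamma\mapsto A_\gamma$ sends $\pi$ into the unipotent group $\exp\ft$, where $s$ is a polynomial function. So there the linear extension of $\gamma\mapsto s(A_\gamma)$ vanishes on a power of the augmentation ideal. By Lemma~\ref{lem:slice} the same holds for $\chi$.

The lantern relation states that the product of the four boundary twists equals a product of three twists, one for each way of separating the holes into two pairs. By Lemma~\ref{lem:dehn},
\[
\sum_{i=1}^4\chi(\gamma_i)=\chi(\gamma_1\gamma_2)+\chi(\gamma_2\gamma_3)+\chi(\gamma_1\gamma_2\gamma_3\gamma_2^{-1}).
\]
This is (\ref{eq:seven}) paired with $\varphi_4$ under the perfect pairing $\oint\varphi(A)\varphi_4(A^{-1})$.
\end{proof}

\begin{corollary}\label{cor:three}
We have $\fg(\cX)=\fg_{-2}\oplus\fg_0\oplus\fg_2$, where $\fg_2$ consists of the $e_\lambda$ with $\lambda\in\rH^2(\cX,\bQ)$. The centralizer of $h$ in $G(\cX)$ normalizes $\sA$.
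\end{corollary}

\begin{proof}
For $k\geq0$ let $\mathfrak{d}_{2-2k}$ be the space of operators of degree $2-2k$ and order at most $k$. Their sum $\mathfrak{d}$ is a Lie algebra. By Proposition~\ref{prop:order} and its complex conjugate, it contains the triple $(e_\sigma+e_{\bar\sigma},h,f_\sigma+f_{\bar\sigma})$. Hence $\dim\mathfrak{d}_j=\dim\mathfrak{d}_{-j}$, and $\mathfrak{d}$ lives in degrees $-2,0,2$.

If $e_\lambda$ has the hard Lefschetz property, then $(\mathrm{ad}\,e_\lambda)^2$ is injective on all operators of degree $-2$. So it maps $\mathfrak{d}_{-2}$ onto $\mathfrak{d}_2$, and it follows that $f_\lambda\in\mathfrak{d}$. Thus $\fg(\cX)\subset\mathfrak{d}$.

Operators of order $0$ lie in $\sA$, and operators of order at most $1$ normalize $\sA$. The last claim follows because the centralizer of a torus in a connected group is connected.
\end{proof}

\section{Cohomology rings and Hodge structures}\label{sec:hodge}

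In this section we prove Theorem~\ref{thm:B}. The idea of making $\Phi^\rH$ triangular, by twisting with classes of type $(1,1)$ on both sides, is taken from Abuaf \cite{Ab}.

Use $\Phi^\rH$ to identify the two cohomology spaces. They then share the rational structure, the operator $h'$, the algebra $\sA'$, the form $(-,-)$ and, by Theorem~\ref{thm:A}, the group $G$. We write $h_i$, $\sA_i$, $w_i$ for the objects attached to $\cX_i$.

Choose an ample class on the coarse space of each $\cX_i$, with triple $(e_i,h_i,f_i)$. Let $\fs\subset\fg$ be the rational Lie algebra generated by the two triples, and $\mathbf{S}\subset G$ the corresponding connected group. It commutes with $h'$. Put $k_i=e_i-f_i$.

\begin{lemma}\label{lem:cartan}
The Lie algebra $\fs$ is semisimple. For $i=1,2$, the centralizer $\fk_i$ of $k_i$ in $\fs_\bR$ is a maximal compact subalgebra.
\end{lemma}

\begin{proof}
The operators $e_i$ and $h_i$ are skew for $(-,-)$. By uniqueness so is $f_i$, and hence so is all of $\fs_\bR$. Put $\eta_i=\exp(\pi k_i/2)$. By Weil's formula, the Hodge star on the inertia stack of $\cX_i$ acts on classes of type $(p,q)$ as
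\[
(-1)^{(p+q)(p+q+1)/2}(\sqrt{-1})^{p-q}\,\eta_i.
\]
The scalar here is $(-1)^p$ times a function of $q-p$. Hence there is an operator $C$, a function of $h'$, such that $(x,C\eta_iy)$ is a positive definite Hermitian form.

The adjoint of $u\in\fs_\bR$ for this form is $-\eta_i^{-1}u\eta_i$. So $\fs_\bR$ is reductive, with Cartan involution $\mathrm{Ad}\,\eta_i$. Being generated by copies of $\fsl_2$, it is semisimple.

The element $\sqrt{-1}\,k_i$ is conjugate to $h_i$. By Corollary~\ref{cor:three}, its eigenvalues on $\fs_\bC$ lie in $\{0,\pm2\}$. Therefore the fixed algebra of $\mathrm{Ad}\,\eta_i$ is $\fk_i$.
\end{proof}

\begin{lemma}\label{lem:conjugate}
There are an integer $m$ and elements $u,u'\in\fs$, of degrees $2$ and $-2$ for $h_2$, such that $z=\exp(u')\exp(-u)\exp(me_1)$ satisfies $zh_1z^{-1}=h_2$.
\end{lemma}

\begin{proof}
Let $\fp_i\subset\fs_\bC$ be the parabolic subalgebra of degrees $\leq0$ for $h_i$. In the flag variety of conjugates of $\fp_2$, let $U$ be the open cell of the points $\exp(u)\fp_2$, with $u$ of degree $2$ for $h_2$. It is stable under the parabolic subgroup $P\subset\mathbf{S}$ of degrees $\geq0$ for $h_2$.

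By Lemma~\ref{lem:cartan} and the Iwasawa decomposition, there is a $y\in P(\bR)$ with $y\fk_1y^{-1}=\fk_2$. Consider a simple factor of $\fs_\bC$. On it, $\sqrt{-1}\,yk_1y^{-1}$ and $\sqrt{-1}\,k_2$ define gradings with degrees in $\{0,\pm2\}$ and with the same part of degree $0$. That part is either the whole factor or the Levi subalgebra of a maximal parabolic. In both cases the two elements agree up to sign on the factor.

A computation in $\mathrm{SL}_2$ shows that $\exp(\pm\sqrt{-1}\,e_i)\fp_i$ are the two opposite parabolic subalgebras defined by $\sqrt{-1}\,k_i$. So on each simple factor, $y\exp(\sqrt{-1}\,e_1)\fp_1$ agrees with one of $\exp(\pm\sqrt{-1}\,e_2)\fp_2$. It follows that $\exp(te_1)\fp_1$ lies in $U$ for $t=\sqrt{-1}$, and hence for all but finitely many $t$.

Choose such an integer $m$. Then $\exp(me_1)\fp_1=\exp(u)\fp_2$ for a unique $u$ of degree $2$, and $u$ is rational by uniqueness. The conjugate of $h_1$ by $\exp(-u)\exp(me_1)$ is now a grading element of $\fp_2$. It is moved to $h_2$ by a unique element $\exp(u')$ of the unipotent radical, which is again rational.
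\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $z$ as in Lemma~\ref{lem:conjugate}. The element $zw_1w_2^{-1}$ of $G(\bC)$ centralizes $h_2$, so it normalizes $\sA_2$ by Corollary~\ref{cor:three}. By Theorem~\ref{thm:convolution}, it conjugates $\sA_2$ onto $z\sA_1z^{-1}$. Hence $z\sA_1z^{-1}=\sA_2$.

Undo the identification, and put $\Psi=z\circ\Phi^\rH$. This map is rational, respects the bigradings and conjugates $\sA_1$ onto $\sA_2$. The rule $\Psi e_x\Psi^{-1}=e_{f(x)}$ defines an isomorphism $f$ of graded $\bQ$-algebras and of Hodge structures. We have $\Psi(x)=f(x)\star\Psi(1)$, so $\Psi(1)$ is a unit of degree $0$. This proves (1) and (3).

By Corollary~\ref{cor:three} we have $u=e_\lambda$, for a rational class $\lambda$ of bidegree $(1,1)$. All Galois conjugates of $\lambda$ have this bidegree. By the Lefschetz theorem on $(1,1)$-classes, $\lambda$ is a $\overline\bQ$-linear combination of divisors on sectors of age $0$ and fundamental classes of sectors of age $1$. The product $\star$ is given by an algebraic correspondence. So
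\[
\exp(-e_\lambda)\circ\Phi^\rH\circ\exp(me_1)=\exp(-u')\circ\Psi
\]
and its inverse are algebraic. Their components of degree $0$ are $\Psi$ and $\Psi^{-1}$, which are therefore algebraic too. Multiplication by a rational class of degree $0$ is algebraic, and (2) follows.
\end{proof}

\section{Finiteness of Fourier--Mukai partners}\label{sec:finite}

In this section we prove Theorem~\ref{thm:C}. Let $X$ be a hyperk\"ahler variety of dimension $2d$. By Huybrechts and Nieper-Wi{\ss}kirchen \cite{HN}, every Fourier--Mukai partner $Y$ of $X$ is hyperk\"ahler.

\subsection{The second cohomology of a partner}

\begin{proposition}\label{prop:lattices}
As $Y$ runs over the Fourier--Mukai partners of $X$, the integral Hodge structures $\rH^2(Y,\bZ)$, equipped with the form $\lambda\mapsto\int_Y\lambda^{2d}$, fall into finitely many isomorphism classes.
\end{proposition}

\begin{proof}
For each $Y$ choose an equivalence, and use it to identify $\rH(Y,\bQ)$ with $\rH(X,\bQ)$. This respects $h'$ and $\fg=\fg(X)$. It also respects the lattice $\Lambda$ of Mukai vectors of classes in topological $K$-theory \cite{AT}. The variety $Y$ contributes the filtration $F_Y^k=\rH^{\geq k}(Y,\bQ)$.

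Let $G'\subset G(X)$ be the largest connected $\bQ$-subgroup that commutes with $h'$. It is the connected centralizer of the Hodge group. The Hodge group is reductive and $G(X)$ is semisimple \cite{LL}, so $G'$ is reductive. The filtration $F_X$ is defined by a cocharacter of $G'$, so its stabilizer $P$ is a parabolic subgroup. By Lemma~\ref{lem:conjugate}, every $F_Y$ lies in the $G'(\bQ)$-orbit of $F_X$.

The stabilizer $\Gamma$ of $\Lambda$ in $G'(\bQ)$ is an arithmetic group. Hence $\Gamma\backslash G'(\bQ)/P(\bQ)$ is finite \cite[15.6]{Bo}. So the data $(\Lambda,h',\fg,F_Y)$ fall into finitely many isomorphism classes.

These data determine the objects in the proposition, up to the sign of the form. Indeed, the filtration $F_Y$ on $\Lambda$ has
\[
\mathrm{gr}^0\Lambda=\rH^0(Y,\bZ),\qquad\mathrm{gr}^2\Lambda=\rH^2(Y,\bZ),\qquad\mathrm{gr}^{4d}\Lambda=\rH^{4d}(Y,\bZ).
\]
The inclusions from left to right hold because rank, first Chern class and Euler characteristic are integral. Topological line bundles and the class of a point give the opposite inclusions.

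The operator $h'$ gives the Hodge structure on $\mathrm{gr}^2\Lambda$. For $\lambda\in\mathrm{gr}^2\Lambda$, the operator $e_\lambda$ is the unique element of $\fg$ that raises the filtration by $2$ and sends $1\in\mathrm{gr}^0\Lambda$ to $\lambda$. Finally, $e_\lambda^{2d}\colon\mathrm{gr}^0\Lambda\to\mathrm{gr}^{4d}\Lambda$ is multiplication by $\int_Y\lambda^{2d}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
By Proposition~\ref{prop:lattices} and the Fujiki relation, we may fix the Fujiki constant of $Y$ and the Hodge structure $\rH^2(Y,\bZ)$ with its Beauville--Bogomolov form. Fix also a primitive class $\lambda$ of positive square in this lattice.

Each $Y$ deforms to a variety on which $\lambda$ or $-\lambda$ is ample. These varieties have the same volume, so they form a bounded family by the theorem of Koll\'ar and Matsusaka. Thus only finitely many deformation types occur; this is the argument of \cite{Hu}.

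For each deformation type, the moduli space of marked manifolds has finitely many components. Two points of one component with the same period are birational. For both statements see \cite{V13} and \cite[\S\S~2, 7]{Ma}. So the partners lie in finitely many birational classes.

It remains to see that a given $Y$ has finitely many hyperk\"ahler birational models. By Markman and Yoshioka \cite{MY}, this holds as soon as the primitive wall divisors in $\mathrm{NS}(Y)$ have bounded square. For $b_2\geq5$ such a bound is a theorem of Amerik and Verbitsky \cite{AV20}. For $b_2=3$ the Picard rank is $1$, and there are no wall divisors.

Let $b_2=4$, and choose a primitive transcendental class $t$ of positive square. The periods of the deformations of $Y$ on which $t$ is ample form a non-empty Zariski open subset of an arithmetic quotient of the disc \cite[\S~8]{Ma}. A wall divisor $\delta\in\mathrm{NS}(Y)$ is orthogonal to $t$, and it remains a wall divisor wherever it has type $(1,1)$ \cite{AV15}. So the point of the disc orthogonal to $\delta$ maps to the finite complement of that open subset. This point determines the primitive class $\delta$ up to sign. Hence the classes $\delta$ lie in finitely many orbits under isometries, and their squares are bounded.\qed

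\end{document}
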